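\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\LL}{\mathcal L}
\newcommand{\II}{\mathcal I}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\ls}{\lesssim}

\title{The two-fifths law for a liquid thin film coarsening model with vanishingly small noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, the coarsening rate of a one-dimensional liquid thin film is determined from above and from below. The model has a Lennard-Jones potential and a linear mobility, and it is perturbed by a conservative noise whose amplitude $\sigma$ may be smaller than any power of the inverse system size. The initial state is any dewetted film with evenly distributed mass and energy; it may even be a steady state. We prove that, with high probability, the energy density is $t^{-1/5}$ and the number of droplets per unit length is $t^{-2/5}$, up to powers of $\log(1/\sigma)$. These estimates hold everywhere in space, and at every time until the droplet spacing reaches the system size. This is the law predicted by Glasner and Witelski, for which only a one-sided, time-averaged bound was known at the PDE level. The main step is an instability analysis for slowly evolving droplet arrays with arbitrary gaps, including droplets that are almost in contact.
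\end{abstract}

\section{Introduction}

A thin liquid film on a partially wetting substrate breaks up into droplets, which exchange mass through a precursor layer. Large droplets grow and small ones disappear. In the lubrication approximation~\cite{ODB}, the height $h>0$ of the film satisfies
\begin{equation}\label{eq:model}
\partial_th=\partial_x\big(\mathcal M(h)\partial_x\mu\big),\qquad \mu=U'(h)-h_{xx},
\end{equation}
which is a gradient flow of $E=\int e\,dx$, with $e=\frac12h_x^2+U(h)$. We take the Lennard-Jones potential
\[
U(h)=1+\tfrac13h^{-8}-\tfrac43h^{-2},
\]
normalized so that its minimum is $U(1)=0$. Zhang, Wang, Wise and Zhang~\cite{ZWWZ} designed and analyzed positivity-preserving, energy stable schemes for this energy, and used them to measure a power law for its decay, in two dimensions and with constant mobility. Their parameter $\varepsilon$ is our unit of length. Our purpose is to prove such a power law.

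The expected exponents in one dimension were found by Glasner and Witelski~\cite{GW}; see also~\cite{GORS,GrW}. A droplet of radius $R$ has mass of order $R^2$, energy $R$ and pressure $1/R$. The spacing is of order $R^2$, so the flux between neighbors is $R^{-3}$ and the lifetime is $R^5$. Hence the energy density should decay like $t^{-1/5}$, and the number of droplets like $t^{-2/5}$. For $\mathcal M(h)=h$, Otto, Rump and Slep\v{c}ev~\cite{ORS} proved, by the method of Kohn and Otto~\cite{KO}, that the energy cannot decay faster than this in a time-averaged sense.

The opposite bound is false without some genericity, since a periodic array of droplets stays periodic. Two-sided estimates are known for the mean-field Lifshitz--Slyozov--Wagner equation~\cite{Con}. For a lattice model of mass exchange, a one-sided bound is proved in~\cite{HNV}, and special solutions with the expected rate are constructed in~\cite{Eic}. To our knowledge, it has not been shown that solutions of~\eqref{eq:model} coarsen at any algebraic rate, uniformly in the system size.

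In this paper we prove both bounds, pointwise in time and up to logarithms, for the mobility $\mathcal M(h)=h$ of~\cite{ORS}. The genericity is supplied by a noise that is far too weak to affect the energy balance. No reduction to an ODE system is assumed, and collapses and collisions of droplets are allowed.

The analysis is based on a dichotomy. In a given region, either energy is dissipated at nearly the predicted rate, or the film contains a long train of almost equal, almost stationary droplets. In the latter case we construct a second solution, driven by an almost indistinguishable noise, that separates exponentially from the first. The two solutions cannot both remain almost stationary, so each does so with probability at most about one half. Escape from a saddle in logarithmic time goes back to Kifer~\cite{Kif}, and a comparison of two trajectories is used for this purpose in~\cite{JGNKJ}. Coupling by an adapted shift of the noise is a standard tool for stochastic PDEs~\cite{Hai}. We also use Agmon's exponential weights~\cite{Agm} and the Wasserstein Hessian~\cite{Ott}. The spectrum at a single stationary droplet was studied in~\cite{KRW}. The main difficulty here is to obtain the sharp growth rate along a moving solution, in a window whose exterior is not controlled.

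The paper is organized as follows. Section~\ref{sec:pre} contains the main result and some basic estimates. Droplet trains and their linearization are studied in Section~\ref{sec:train}, and the instability analysis is carried out in Section~\ref{sec:inst}. The coarsening rate is derived in Section~\ref{sec:rate}. Some concluding remarks are made in Section~\ref{sec:end}.

\section{The main result and some preliminary estimates}\label{sec:pre}

All functions of $x$ have period $\Lambda$. Let $\mathcal W$ be $(1-\partial_x^2)^{-10}$ applied to a cylindrical Wiener process on $L^2(\mathbb R/\Lambda\mathbb Z)$. We consider
\begin{equation}\label{eq:spde}
dh=\partial_x(h\,\partial_x\mu)\,dt+\sigma\,\partial_xd\mathcal W,\qquad h(0)=h_0 .
\end{equation}

\begin{thm}\label{thm:main}
For every $\bar h>1$ there is $C_0$ with the following property. Let $\Lambda\ge C_0$, $0<\sigma\le\Lambda^{-C_0}$, $\LL=\log(1/\sigma)$ and $\LL^{C_0}\le r_0\le\sqrt\Lambda$. Suppose that $h_0>0$ has mean $\bar h$, that $\|h_0\|_{H^{18}}\le\Lambda^2$, and that
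\begin{equation}\label{eq:data}
\Big|\int_I(h_0-\bar h)\Big|\le\LL r_0^2\ \text{ for all intervals }I,\qquad
\frac1{|I|}\int_Ie(h_0)\le\frac1{r_0}\ \text{ if }|I|\ge\LL r_0^2 .
\end{equation}
Then, with probability at least $1-1/\Lambda$, the solution of~\eqref{eq:spde} exists up to time $\Lambda^{5/2}$, and
\begin{equation}\label{eq:law}
\LL^{-C_0}t^{-1/5}\le\frac1{|I|}\int_Ie\le\LL^{C_0}t^{-1/5},\qquad
\LL^{-C_0}t^{1/5}\le\max_Ih\le\LL^{C_0}t^{1/5}
\end{equation}
for all $t\in[r_0^5,\Lambda^{5/2}]$ and all intervals with $|I|\ge\LL^{C_0}t^{2/5}$. On the same event and time interval, the number $N(t)$ of components of $\{h>2\}$ per period with height at least $\LL^{-C_0}t^{1/5}$ satisfies
\[
\LL^{-3C_0}t^{-2/5}\le N(t)/\Lambda\le\LL^{3C_0}t^{-2/5}.
\]
\end{thm}

\begin{rem}
If $\sigma=\Lambda^{-k}$ with any fixed $k\ge C_0$, the initial energy density only has to be below a negative power of $\log\Lambda$, and all the losses are powers of $\log\Lambda$. Condition~\eqref{eq:data} prescribes neither the shapes nor the separation of the droplets.
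\end{rem}

We put $u=h-1$, and let $s$ be the primitive of $h-\bar h$ that initially has mean zero and satisfies $ds=J\,dt+\sigma\,d\mathcal W$. The flux, the stress and the dissipation rate are
\[
J=h\mu_x,\qquad T=u\mu-U(h)+\tfrac12h_x^2,\qquad D_I=\int_Ih\mu_x^2 .
\]
They satisfy $T_x=u\mu_x$ and $J=(\mu+T)_x$. We fix $h_c=1.1$; then $U''\ge3$ on $(0,h_c]$. Points with $h>h_c$ are called wet, and the others dry.

We use parameters
\[
\LL\ll G\ll\delta^{-1}\ll\eps^{-1}\ll K\ll r_0 .
\]
Each of $G,\delta^{-1},\eps^{-1},K$ is the integer part of a sufficiently large fixed power of its predecessor, and $C_0$ is chosen last. The constants $c,C$, and those in $\ls$ and $\simeq$, depend only on $\bar h$. We write $a\la b$ for $a\le\LL^Cb$, and $\delta'$ for any quantity of modulus at most $G^C\delta$. A quantity is \emph{negligible} if it is at most $\Lambda^C\sigma^{1/2}$.

\subsection{Rough bounds}

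Let $dO=-(1+\partial_x^4)O\,dt+d\mathcal W$ with $O(0)=0$, and let $\mathcal G_t$ be the event that $\|O\|_{H^{21}}\le\Lambda^2$ on $[0,t]$. By the standard Gaussian estimates~\cite{DZ}, $\mathcal G_{\Lambda^3}$ has probability at least $1-\Lambda^{-2}$. A control $f$ is called \emph{small} if $\|f\|_{L^2_tH^{20}}+\|f\|_{L^\infty_tH^{10}}\le\sigma^2$.

\begin{lem}\label{lem:rough}
On $\mathcal G_t$, with $t\le\Lambda^3$, the equation $ds=(J+f)\,dt+\sigma\,d\mathcal W$ has a unique solution on $[0,t]$ for every small control, and
\[
\|h\|_\infty+\|1/h\|_\infty+\|s\|_{L^\infty_tH^{19}}+\|s\|_{L^2_tH^{21}}\le\Lambda^C .
\]
Moreover, $\hat s=s-\sigma O$ solves $\hat s_t=J(\hat s)$ up to a term that is negligible in $H^{10}$.
\end{lem}

\begin{proof}
We have $\hat s_t=-hs_{xxxx}+hU''(h)s_{xx}+\sigma(1+\partial_x^4)O+f$. This is a quasilinear parabolic equation, which is locally well posed while $h>0$. Suppose that $E\le2\Lambda$. Since $|h_x|\sqrt{2U}\le e$, the quantities $h$, $1/h$ and $\|h_x\|_{L^2}$ are at most $C\Lambda$. Apply $\partial_x^{17}$ and test with $\partial_x^{21}\hat s$. By the Gagliardo--Nirenberg inequality, the commutator and the lower order term have norm at most $\Lambda^C(1+\|\partial_x^{21}s\|_{L^2})^{37/38}$. They are absorbed by the leading term, which gives the stated bounds. The last assertion follows from these bounds. It shows that the energy increases only negligibly, so $E\le2\Lambda$ persists.
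\end{proof}

In all pathwise estimates we work with $\hat s$, drop the hat, and omit the negligible terms. In the linearized equation, this changes the coefficients of a fourth order operator by negligible amounts in $C^2$. The resulting terms are absorbed by the coercive terms below, whose constants are at least $\Lambda^{-C}$.

\subsection{Local estimates for the energy and the pressure}

An \emph{exponential weight at scale $\ell\ge1$} is the periodization $\chi$ of $\exp(-\sqrt{1+(x-x_0)^2/\ell^2})$. We put $E_\chi=\int\chi e$ and $D_\chi=\int\chi h\mu_x^2$.

\begin{lem}\label{lem:local}
We have
\begin{equation}\label{eq:dry}
\int\chi\,\big(hU'(h)^2+e\,1_{\rm dry}\big)\ls\int\chi\,\big(\mu^2+(|\mu|+\ell^{-1})e\big).
\end{equation}
If $\chi_1\ge0$ and $\ell|\chi_1'|+\ell^2|\chi_1''|\ls\chi$, then
\begin{equation}\label{eq:local}
\frac d{dt}E_{\chi_1}+D_{\chi_1}\ls\frac{\sqrt{D_\chi}}\ell
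\Big(\int\chi\big[(1+h)\mu^2+(|\mu|+\ell^{-1}+\ell^{-2}h)e\big]\Big)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $F(h)=U'(\min(h,h_c))$. Testing the definition of $\mu$ with $\chi F$ gives
\[
\int\chi(U'F+F'h_x^2)=\int\chi\mu F-\int\chi'Fh_x .
\]
The left side controls that of~\eqref{eq:dry}. On the right we use Young's inequality on the dry set, and $|F|+|Fh_x|\ls e$ on the wet set. This proves~\eqref{eq:dry}. The left side of~\eqref{eq:local} equals $\int((\chi_1'h_x)_x-\chi_1'\mu)J$. We conclude by Cauchy's inequality, $h_{xx}=U'-\mu$ and~\eqref{eq:dry}.
\end{proof}

\begin{lem}\label{lem:press}
Let $|I|\ge C(1+\|s\|_\infty)$ and $E_I=\int_Ie\le c|I|$. Then
\[
\max_I|\mu|\ls\frac{E_I}{|I|}+\sqrt{|I|D_I},\qquad
\frac{|I|}{E_I}\ls\max_Ih\ls1+\min\big(E_I,(|I|E_I)^{1/3}\big).
\]
\end{lem}

\begin{proof}
The interval contains a dry point. The upper bounds for $h$ follow by integrating $|h_x|\sqrt{2U}$ and $|h_x|\sqrt h$. Let $v=(h-\frac{1+\bar h}2)_+$, and let $\chi$ be a cutoff adapted to $I$. Then $\int\chi^2v\gtrsim|I|$, while $|I\cap\{v>0\}|\ls E_I$. This gives the lower bound. Testing the definition of $\mu$ with $\chi^2v$ gives $|\int\chi^2v\mu|\ls E_I$, so $|\mu|\ls E_I/|I|$ at some point. Finally, the oscillation of $\mu$ is at most $(D_I\int_I1/h)^{1/2}$, and $1/h\ls1+e$.
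\end{proof}

\section{Droplet trains and their linearization}\label{sec:train}

\subsection{The droplet profile}

Let $R\gtrsim r_0$ and $1\le g\ls R^2$, and let $B$ be a constant. We put
\[
p=\frac{\sqrt2}R,\qquad P_R(x)=\frac{(R^2-x^2)_+}{\sqrt2R},\qquad\lambda_0=\frac1{gR^3},\qquad \HH=-\partial_x^2+U''(h).
\]
Consider an interval $I$ with $|I|\ls G^6R^2$, and write $D=D_I$. Its wet components $\Delta_i$ are the \emph{droplets}, and its dry components $\Gamma_i$ are the \emph{gaps}, with $\Gamma_i$ to the left of $\Delta_i$. Their common endpoints are the \emph{contact points}, and $d(x)$ is the distance to the nearest one. We call $h$ a \emph{train} on $I$ if:
\begin{itemize}
\item $I$ begins and ends with truncated droplets, whose lengths are in $[0.9R,1.1R]$;
\item all gaps have length at least $g/2$, and $D\le\delta^2gR^{-4}$;
\item $|\mu-p|\le\delta p$ and $|T|\le B/R$ at the contact points.
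\end{itemize}
In particular $R\sqrt D\ls\delta$. The midpoint of a complete droplet $\Delta_i$ is denoted by $X_i$.

\begin{lem}\label{lem:profile}
A train has the following properties.

\noindent{\rm(a)} A complete droplet has length $2R(1+\delta')$ and energy $\frac83R(1+\delta')$, and on it $h=P_R(x-X_i)+\delta'R$. On all droplets, $h\simeq1+d$, $|h_x|\ls1$, $\mu=p(1+\delta')$ and $|T|\ls h/R$.

\noindent{\rm(b)} Every gap has length $\gtrsim\log R$. On it, $|u|\ls e^{-d}+p+\sqrt{dD}$ and $\|h_x\|_{H^2(\{d\ge\LL\})}\ls\sqrt D$.

\noindent{\rm(c)} If $g\ge G$, then $T=\delta'h/R$ within distance $2\LL$ of the droplets, and $|\int_{\Delta_i}J|\la\sqrt D$ for complete droplets.

\noindent The lemma remains valid with $\delta$ replaced by any number in $[\eps^4,\delta]$.
\end{lem}

\begin{proof}
Enter a droplet from a contact point. As long as $h\ls R$, the distance covered is at most $3R$ and $\int dx/h\la1$, Cauchy's inequality gives $\mu=p(1+\delta')$ and $T=\delta'$. We use
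\begin{equation}\label{eq:ode}
\tfrac12h_x^2=U-u\mu+T,\qquad h_{xx}=U'-\mu .
\end{equation}
By the first identity, $|h_x|\simeq1$ while $h\le R/2$, and $|h_x|=\sqrt2+\delta'$ at height $\delta R$. By the second, $h_{xx}=-p(1+\delta')$ above that height. This determines the profile and confirms the provisional assumptions. The bound for $T$ follows from $|T(x)-T(c)|\ls h\sqrt D$, where $c$ is the nearest contact point.

At the minimum $m$ of $h$ in a gap, $U'(m)\ge\mu\ge-|\delta'|m^{-1/2}$. Hence $m\ge0.9$ and $|\mu-p|\ls\delta p+\sqrt{dD}$. We have $-u_{xx}+(U'/u)u=\mu$ and $\HH h_x=\mu_x$, and both potentials are at least $3$. This gives the two estimates in (b). If the gap is shorter than $2\LL$, then $|T|\ls1/R$ there. So $|u|\ls R^{-1/2}$ at the minimum, and $|h_x|\ls|u|+R^{-1/2}$ throughout, which bounds the length from below.

Let $U^*(\mu)=\max_{h\le h_c}(u\mu-U)$. At the dry points with $d=\LL$ we have $|h_x|+|U'-\mu|\ls\sqrt D$, and so $T=U^*(\mu)+O(D)=O(p^2)$. Part (c) follows by integrating $T_x=u\mu_x$ from these points, and $J=(\mu+T)_x$ between the two such points next to a droplet.
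\end{proof}

\subsection{The linearized equation}

For a function $S$ we always write $w=S_x$ and $\xi=S/h$. Let $\langle S,S'\rangle=\int SS'/h$, with norm $\|\cdot\|$, so that $D=\|J\|^2$. The linearization of $s_t=J$ is
\begin{equation}\label{eq:lin}
S_t=\mathcal AS:=h(\HH w)_x+\mu_xw=(h\HH w+h_xw_x-h_{xx}w)_x .
\end{equation}
Both $J$ and $u$ solve this equation. Define $Q(S)=\int(w_x^2+U''w^2)$ and
\begin{equation}\label{eq:hess}
\mathcal B(S)=Q(S)-\int\mu_x\xi w+\frac12\int J_x\xi^2
=\int\big(h^2\xi_{xx}^2+8hh_x\xi_x\xi_{xx}+(6h_x^2+h^2U'')\xi_x^2\big).
\end{equation}
The two expressions are the second derivative at $z=0$ of the energy of the push-forward of $h$ by $x+z\xi(x)$, computed in the new and in the old variable. If $\chi$ is transported by the fluid velocity $-\mu_x$, then a solution of~\eqref{eq:lin} satisfies
\begin{equation}\label{eq:lag}
\frac12\frac d{dt}\langle S,\chi S\rangle=-\mathcal B(S,\chi S).
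\end{equation}

Let $W(h)={\rm sign}(u)\sqrt{2U(h)}$. This function is smooth. As $h\to\infty$, we have $W\to\sqrt2$, $W'=O(h^{-3})$ and $W''=O(h^{-4})$. From~\eqref{eq:ode},
\begin{equation}\label{eq:HW}
\HH W=\mu(W'+2uW'')-2TW'' .
\end{equation}
For a contact point $c$, let $\zeta_c$ solve $\HH\zeta_c=0$ in the adjacent gap, with value $W$ at $c$ and $0$ at the other end. Then $0\le\zeta_c\ls e^{-|x-c|}$. We decompose
\[
w=W\eta\ \text{ on droplets},\qquad w=\eta(a)\zeta_a+\eta(b)\zeta_b+w^\circ\ \text{ on a gap }[a,b],
\]
so that $w^\circ(a)=w^\circ(b)=0$. If $w$ vanishes at the ends of $I$, then
\begin{equation}\label{eq:Q}
\begin{split}
Q(S)={}&\int_{\rm wet}\big(W^2\eta_x^2+\eta^2W\HH W\big)+\sum_c\eta(c)^2\int\zeta_c\HH W\\
&+\sum_{[a,b]}q_{ab}\big(\eta(a)-\eta(b)\big)^2+\int_{\rm dry}\big((w^\circ_x)^2+U''(w^\circ)^2\big),
\end{split}
\end{equation}
where $q_{ab}=\zeta_a\zeta_b'-\zeta_a'\zeta_b>0$. To check this, integrate by parts on the droplets, which leaves the boundary terms $\pm WW_x\eta^2$. On a gap, $W-\zeta_a-\zeta_b$ vanishes at both ends. So Green's formula for $\zeta_c$ and $W$ produces the same boundary terms with the opposite sign.

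We introduce
\[
n(S)^2=\int_{\rm wet}(\eta_x^2+R^{-2}\eta^2)+\|w^\circ\|_{H^1({\rm dry})}^2,\qquad
\|S\|_*^2=\|S\|^2+\frac{n(S)^2}{\lambda_0},
\]
\[
Y(S)^2=\int_{\rm wet}\xi^2+\sum_i\max_{\Gamma_i}\xi^2 .
\]
We abbreviate $n_J=n(J)$ and $Y_J=Y(J)$. A subscript $i$ denotes the part of a norm that comes from $\Gamma_i\cup\Delta_i\cup\Gamma_{i+1}$. Note that $\sum_i\max_{\Delta_i}\eta^2\ls Rn^2$. Hence $|h_t|$ and the speeds of the contact points are $\ls\sqrt Rn_J$.

\begin{lem}\label{lem:basic}
If $w$ vanishes at the ends of $I$, then $Q(S)\ge cn^2-CR^{-3}\|S\|^2$. For arbitrary $S,S',S''$,
\begin{gather}
Y^2\la g^{-1}\|S\|^2+\sqrt R\,\|S\|\,n\ls g^{-1}\|S\|\,\|S\|_*,\label{eq:Y}\\
\int|w\,\xi'\xi''|\ls n(S)\,Y(S')\min\big(\sqrt R\,Y(S'')+\|S''\|,\ \sqrt R\,\|S''\|\big).\label{eq:tri}
\end{gather}
The last two estimates also hold with a subscript $i$.
\end{lem}

\begin{proof}
By~\eqref{eq:HW}, $|W\HH W|\ls R^{-1}h^{-3}$ on droplets, and $\int\zeta_c|\HH W|\ls1/R$. So~\eqref{eq:Q} gives $Q\ge cn^2-CR^{-1}\sum_i\max_{\Delta_i}\eta^2$. The first claim follows by interpolation at scale $R$.

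On a gap, $\max S^2\ls g^{-1}\int S^2+\int|Sw|$, and $\|w\|_{L^2({\rm dry})}\ls\sqrt Rn$. On a droplet, $|\xi|\ls|S(c)|/h+\max|\eta|$, where $c$ is the nearest contact point. Therefore $\xi^2\ls S(c)^2/h^2+|\xi|\max|\eta|$. Since $\int_{\Delta_i}|\xi|\la\|S\|_i$, we obtain the first inequality in~\eqref{eq:Y}. The second holds because $g\ls R^2$. For~\eqref{eq:tri}, we estimate $\eta$ in $L^\infty$ and $w^\circ$ in $L^2$.
\end{proof}

A positive function $\omega(x,t)$ is a \emph{slow weight} if it is constant, in space and time, between the cores $|x-X_i|\le R/2$ of complete droplets, and if across each core $\log\omega$ changes by at most $G^{-3}$, along a fixed smooth profile in $(x-X_i)/R$. Let $\omega_i$ be its value on $\Gamma_i$.

\begin{lem}\label{lem:weight}
Let $S$ vanish on the two end droplets, let $S_t=\mathcal AS+F$, and put $\tilde S=\omega S$. Then $\sum_i\omega_i^2\|S\|_{*,i}^2\la\|\tilde S\|_*^2$, and
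\begin{gather}
\frac12\frac d{dt}\|\tilde S\|^2+Q(\tilde S)-\langle F,\omega^2S\rangle
\la\frac{\lambda_0}{G^3}\|\tilde S\|_*^2+\sqrt Rn_JY(\tilde S)^2+\int\omega^2\big(|\mu_x\xi w|+|J_x|\xi^2\big),\label{eq:weight}\\
R^{-5}\sum_i\Big(\int_{\Delta_i}(\omega-\omega_i)S\Big)^2\la G^{-6}\lambda_0\|\tilde S\|_*^2 .\label{eq:moment}
\end{gather}
\end{lem}

\begin{proof}
On a droplet, $|\tilde S|\ls Y_i(\tilde S)+R^{3/2}n_i(\tilde S)$. Together with~\eqref{eq:Y}, this gives~\eqref{eq:moment}. It also gives
\[
\int_{\rm cores}\big(\tilde S_{xx}^2+R^{-2}\tilde S_x^2+R^{-4}\tilde S^2\big)\ls n(\tilde S)^2+R^{-3}Y(\tilde S)^2\la\lambda_0\|\tilde S\|_*^2 ,
\]
which implies the first claim. Since $|U''|\ls R^{-4}$ on the cores, $CG^{-3}$ times this integral bounds $|Q(S,\omega^2S)-Q(\tilde S)|$. The term containing $\omega_t$ is $\ls\max_i|\dot X_i|\,Y(\tilde S)^2$. The remaining terms are the last two in~\eqref{eq:weight}.
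\end{proof}

\section{The instability analysis}\label{sec:inst}

Fix $r\ge r_0$ with $L=Kr^2\le\Lambda$. We consider the bounds
\begin{equation}\label{eq:stage}
\|s\|_\infty\ls L,\qquad\int_Ie\ls L/r\quad\text{whenever }|I|=L,
\end{equation}
with fixed constants. Let $\II$ be an interval whose length is a large constant times $L$. Let $3\II$ and $5\II$ be its concentric enlargements, regarded as subsets of the circle. Put $D_*=C_*K^{-1}r^{-4}$, with $C_*$ a constant.

\begin{thm}\label{thm:inst}
Let $t_0\le\Lambda^3/2$ be a stopping time at which $\mathcal G_{t_0}$ and~\eqref{eq:stage} hold, $\int_\II e\gtrsim L/r$ and $D_{5\II}\le D_*$. There is a duration $1\le\tau\la r^5$, known at time $t_0$, such that the event
\[
\mathcal Q=\mathcal G_{t_0+\tau}\cap\Big\{\eqref{eq:stage}\text{ holds on }[t_0,t_0+\tau],\ \int_{t_0}^{t_0+\tau}D_{5\II}\,dt\le D_*\tau\Big\}
\]
has probability at most $2/3$, conditionally on the past up to $t_0$.
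\end{thm}

The proof occupies this section. We shift $t_0$ to $0$. All choices below depend only on $h(0)$ and can be made measurably.

\subsection{Choice of a train}

At time $0$, Lemma~\ref{lem:press} gives $|\mu|\ls1/r$ on $5\II$. The mean of $|T|\le e+|u\mu|$ is then $\ls1/r$, and its oscillation is $\ls\sqrt{LD_*}\ls1/r$. So $|T|\ls1/r$.

By~\eqref{eq:dry} with $\ell=r$, the dry part of $\II$ has energy $O(L/r^2)$. On the wet part, $U\le2(U+T)=h_x^2+2u\mu$. Testing the definition of $\mu$ with a cutoff times $(h-h_c)_+$ bounds the integral of $h_x^2$ over this part. We obtain
\[
L/r\ls\int_\II e\ls\int_{3\II}\mu_+(h-h_c)_++L/r^2 .
\]
Hence the set $\{\mu\ge c/r\}$ carries a mass $\gtrsim L$ of $(h-h_c)_+$. Cut $3\II$ into pieces of length $CG^6r^2$. One of them contains a point where $p:=\mu\ge c/r$, and carries a mass $\gtrsim CG^6r^2$. In and near this piece, $|\mu-p|\le K^{-1/3}p$. By~\eqref{eq:ode}, its wet components are droplets of radius $R=\sqrt2/p\simeq r$, and Lemma~\ref{lem:profile} applies with $\eps^4$ in place of $\delta$. We choose $B$ so that $|T|\le B/(2R)$. If $C$ is large, there is a gap of length $\ls R^2$ with more than $G^6$ droplets on either side.

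For $1\le j\le G^2$, consider the window that contains $jG^4$ droplets on either side of this gap and ends at midpoints of gaps. The length of its shortest gap is monotone in $j$. So this length lies in $[g,2g]$, for some $g\ls R^2$, on a run of at least $cG^2/\LL$ consecutive values of $j$. For the windows $I$ of this run we define a growth rate, in one of two ways.

In the \emph{long gap case} $g\ge G$, let $g_i$ be the gap lengths at time $0$, and put
\begin{equation}\label{eq:jacobi}
\lambda(I)=\max\Big\{\gamma\sum_i(y_{i+1}-y_i)^2:\ \sum_ig_iy_i^2=1\Big\},\qquad\gamma=\frac3{4R^3},
\end{equation}
where $y_i=0$ unless $\Gamma_i\subset I$. Clearly $\lambda(I)\simeq\lambda_0$.

In the \emph{short gap case} $g<G$, put $\lambda(I)=\max\{-Q(S):S\in H_0^2(I),\ \|S\|=1\}$, computed at time $0$. Lemma~\ref{lem:basic} gives $\lambda(I)\ls R^{-3}$. For a lower bound, take $|h_x|$ on one droplet and continue it to the first zero of $h_x$ on either side. If there is none within distance $2\LL$, cut it off there. By $\HH h_x=\mu_x$, the form $\int(w_x^2+U''w^2)$ has modulus $\la\sqrt D\ll p$ on this function. Now replace the function by $1$ on the central interval where $|h_x|\le1$. This lowers the form by $2p(1+\delta')$. Combine the functions for the two neighbors of the shortest gap into a $w$ of mean zero. Then $Q(S)\le-p$ and $\|S\|^2\la gR^2$.

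In both cases $\lambda_0\la\lambda(I)\ls G\lambda_0$, and $\lambda(I)$ is monotone in $j$. So the run contains four consecutive windows $I_1\subset I_2\subset I_3\subset I_4$ with
\begin{equation}\label{eq:lambda}
\lambda:=\lambda(I_1),\qquad\lambda(I_4)\le(1+G^{-1})\lambda .
\end{equation}
We define $\tau$ by
\[
\sigma^3e^{\lambda\tau}=\rho:=\eps^{3/2}R^{-2}/\lambda .
\]
Then $\lambda\tau\simeq\LL$ and $R^3\ls\tau\la gR^3$.

\subsection{Persistence of the end droplets}

From now on we work on $\mathcal Q$. Let $X_\pm(t)$ be the fluid particles that start at the tops of the two outermost droplets of $I_3$. The function $s+\bar hx$ is constant along them. These two droplets will shield the train from its exterior.

\begin{lem}\label{lem:wall}
For $t\le\tau$ we have $|h-P_R(x-X_\pm)|\ls\sqrt\eps R$ on $|x-X_\pm|\le R$. On the set $\Omega=\{|x-X_\pm|\le R/2\}$,
\begin{equation}\label{eq:wall}
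\sup_{t\le\tau}D_\Omega+\int_0^\tau\!\!\int_\Omega R^2\mu_{xxx}^2\ls R^{-3}D_*\tau .
\end{equation}
\end{lem}

\begin{proof}
Put $\ell=R$ if $g\le R/\eps$, and $\ell=\sqrt\eps g$ otherwise. Let $\chi$ be the exponential weight at scale $\ell$ with center $x_0=X_\pm(0)$. It is negligible outside $I_4$, so initially $E_\chi\ls R$ and $\int\chi(1+h)\ls R^2$.

By Lemma~\ref{lem:press}, $h\ls K^{2/3}R$, and the time average of $\max_{5\II}\mu^2$ is $\ls R^{-2}$. As long as the two initial bounds hold with doubled constants, the last integral in~\eqref{eq:local} therefore has time average $\ls K^{2/3}$. Moreover $\tau\sqrt{D_*}\la\eps^{-1}K^{-1/2}\ell R$. For any $\chi_1$ as in Lemma~\ref{lem:local}, it follows that $E_{\chi_1}$ increases by at most $\eps^3R$, and $\int\chi_1h$ changes by at most $\eps^3R^2$. Taking $\chi_1=\chi$, we see that the two bounds persist. We also obtain
\begin{equation}\label{eq:L1}
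\int_{|x-x_0|\le4\ell}|s(t)-s(0)|\ls R\tau\sqrt{D_*}\le K^{-1/3}\ell R^2 .
\end{equation}
If $\ell=R$, we interpolate between~\eqref{eq:L1} and $\int s_{xx}^2\ls R$. This gives $R|h(t)-h(0)|+|s(t)-s(0)|\le\eps R^2$, which proves the first claim.

Otherwise $\ell\gg R$, and only one droplet is initially within $4\ell$ of $x_0$. Let $v$ be $(u-\eps^3R)_+$, restricted to those components of its positivity set that meet $|x-x_0|\le2\ell$. Suitable cutoffs $\chi_1$ give
\[
\int v\ge\tfrac{2\sqrt2}3R^2(1-C\eps^3),\qquad\tfrac12\int v_x^2+|\{v>0\}|\le\tfrac83R(1+C\eps^3).
\]
A component of mass $m$ and length $2a$ contributes $2a+\frac{3m^2}{4a^3}+\frac12\int(v-\bar v)_x^2$ to the second expression. Here $\bar v$ is the parabola with the same mass and support. The minimum over $a$ is a constant times $\sqrt m$, and it equals $\frac83R$ for $m=\frac{2\sqrt2}3R^2$. By strict concavity in $m$, the function $v$ is within $C\eps R$ of a translate of $P_R$. By~\eqref{eq:L1}, $s$ has changed by at most $\eps R^2$ at some point beside this droplet. The rest of the film up to that point has mass $\ls\sqrt\eps R^2$. So the center of the parabola is within $C\sqrt\eps R$ of $X_\pm(t)$.

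On $|x-X_\pm|\le3R/4$ we now have $h\simeq R$ and $\int h_x^2\ls R$. Apply~\eqref{eq:lag} to $S=J$, with the fourth power of a transported cutoff $\varphi$ that is supported there and equals $1$ on $\Omega$. Interpolation in the second form of~\eqref{eq:hess} gives
\[
\mathcal B(J,\varphi^4J)\ge cR^2\int\varphi^4\mu_{xxx}^2-CR^{-3}D_{5\II}.
\]
Integration in time proves~\eqref{eq:wall}.
\end{proof}

\subsection{Spectral estimates}

We say that a solution $h$, with the given state at time $0$, has property (A) at time $t$ if:
\begin{quote}
(A) It is a train on $[X_-(t),X_+(t)]$, and each contact point has moved by at most $\delta g$. In the short gap case, also $|h(t)-h(0)|\le\delta$ between the outermost contact points.
\end{quote}
In the short gap case we keep the points $c$ of Section~\ref{sec:train} at their initial positions. All the formulas remain valid, since $h(c)=h_c+\delta'$. We define
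\[
\PP(S)=Q(S)+(1+G^{-1/3})\lambda\|S\|^2+CG^{-1/2}R^{-5}\sum_i\Big(\int_{\Delta_i}S\Big)^2 ,
\]
where the last term is present only in the long gap case. It penalizes translations of the droplets.

\begin{lem}\label{lem:spec}
Under {\rm(A)}, $\PP(S)\ge G^{-2}n(S)^2$ for every $S$ that vanishes on the end droplets. There is a function $\psi(t)$, supported on $I_1$ and the gaps at its ends, such that $\psi(0)$ depends only on $h(0)$, and
\[
\big|\|\psi\|-1\big|\le G^{-1/2},\qquad\PP(\psi)\ls G^{-1/3}\lambda,\qquad\|\psi\|_*\le G^C,\qquad\|\psi_t\|\le G^C\lambda_0R^2\|J\|_* .
\]
The last norm is taken over $I_2$.
\end{lem}

\begin{proof}
\emph{Long gaps.} The numbers $q_{ab}$ are negligible. For $d\le2\LL$, the maximum principle gives $\zeta_c=W+O(1/R)$. Where $h\le1/\delta$, we also have $h_x^2=W^2+O(1/(\delta R))$. By~\eqref{eq:HW} and Lemma~\ref{lem:profile}(c), the total coefficient of $\eta^2$ in~\eqref{eq:Q} near a contact point is
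\[
p\int_1^\infty(W'+2uW'')\,dh+\delta'p=-\frac2R(1+\delta').
\]
We may replace $\eta$ there by $\eta(c)$, with an error $O(R^{-1/2}n^2)$. Next, make $\eta$ constant on the two layers $d\le\delta^2R$ of each droplet. This changes it by $\ls\delta\sqrt Rn_i$, and discards a term of~\eqref{eq:Q} that controls $\int\eta_x^2$ on the layers. Outside the layers, $W^2=2+\delta'$. After rescaling the droplet to $(-1,1)$, its contribution becomes $\frac2Rq(\eta)-\gamma m_i^2+\delta'n_i^2$, where $m_i=\int_{\Delta_i}w$ and
\[
q(\eta)=\int_{-1}^1\eta_x^2-\eta(1)^2-\eta(-1)^2+\frac34\Big(\int_{-1}^1\eta\Big)^2 .
\]
The functions $x$ and $1+x^2$ lie in the kernel of the bilinear form $q$. By subtracting them we may assume $\eta(\pm1)=0$. Hence $q\ge0$, and $q(\eta)+(\int\eta)^2+(\int x\eta)^2\gtrsim\|\eta\|_{H^1}^2$. Using a fraction $CG^{-1/2}$ of the last inequality, we get
\[
Q(S)\ge G^{-1/2}n^2-(1+CG^{-1/2})\gamma\sum_im_i^2-CG^{-1/2}R^{-5}\sum_i\Big(\int_{\Delta_i}(x-X_i)w\Big)^2 .
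\]
The last integral is $-\int_{\Delta_i}S+O(RY_i)$. Let $y_i$ be the mean of $S$ on $\Gamma_i$. On that gap, $|S-y_i|^2\ls\|S\|_in_i+Rn_i^2$. Therefore
\[
\gamma\sum_i(m_i-y_{i+1}+y_i)^2\ls R^{-1/2}\lambda_0\|S\|_*^2,\qquad
\sum_ig_iy_i^2\le(1+\delta')\|S\|^2+CY^2 .
\]
The lower bound for $\PP$ follows from~\eqref{eq:Y}, \eqref{eq:jacobi}, \eqref{eq:lambda} and $g\ge G$.

Now let $y$ be a maximizer for $\lambda(I_1)$. Define
\[
\psi_x=\sum_i(y_{i+1}-y_i)\frac{\Psi_i}{\int\Psi_i},\qquad
\Psi_i=\vartheta_i\Big(1+\frac{(x-X_i)^2}{R^2}\Big)W(h).
\]
Here $\vartheta_i$ cuts off between the distances $\LL$ and $2\LL$ from $\Delta_i$. Then $\psi=y_i$ on the rest of $\Gamma_i$. Since $q(1+x^2)=0$, the computation above gives $Q(\psi)=-\lambda(1+\delta')$. Moreover $\int\Psi_i\simeq R$ and $\|\partial_t\Psi_i\|_{L^1}\la\sqrt Rn_J$. All the claims about $\psi$ follow from $\sum y_i^2\le1/g$.

\emph{Short gaps.} Average $\mu=U'-h_{xx}$ against a smooth bump on a core. By (A), the value of $\mu$ at the top of a complete droplet changes by $\delta'R^{-2}$ between the times $0$ and $t$. At the top $T=u\mu-U$, so $T$ changes there by $\delta'/R$. The oscillations of $\mu$ and $T$ over the train are $\ls\sqrt{G^6R^2D}=\delta'/R$. Thus
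\begin{equation}\label{eq:frozen}
|\mu(t)-\mu(0)|+|T(t)-T(0)|=\delta'/R\quad\text{on the train}.
\end{equation}
We also have $q_{ab}\ls1/R$. This is clear for gaps longer than $2\LL$. In a shorter gap, $\zeta_a+\zeta_b\le W+C/R\ls R^{-1/2}$ at the minimum of $h$, and Harnack's inequality gives the same bound for the derivatives. Since $\zeta_a\zeta_b\ls q_{ab}$, a change of size $O(\delta)$ in $U''(h)$ changes $q_{ab}$ by $\delta'/R$. Consequently, for fixed $(\eta,w^\circ)$, the right side of~\eqref{eq:Q} changes by $\delta'n^2$ between the two times.

To transfer a function $S$ from one time to the other, we keep $(\eta,w^\circ)$ fixed. The change in $w$ caused by droplet $i$ and its two functions $\zeta_c$ is $\delta'\max_{\Delta_i}|\eta|\,(1+d)^{-3}$. We remove its integral with a multiple of a fixed bump in the core. The transfer changes $Q$ by $\delta'n^2$, and $\|S\|$ by $\delta'(\|S\|+\sqrt Rn)$. By~\eqref{eq:lambda},
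\[
Q(S)\ge-(1+2G^{-1})\lambda\|S\|^2-|\delta'|n^2\quad\text{at time }t .
\]
A convex combination with Lemma~\ref{lem:basic}, which receives the weight $CG^{-2}$, gives the lower bound for $\PP$. For $\psi(t)$ we take the transfer of a maximizer for $\lambda(I_1)$. Then $n(\psi)^2\ls R^{-3}$ by Lemma~\ref{lem:basic}, and $\|\psi_t\|\la\|h_t\|_\infty\sqrt R\,n(\psi)$. This proves the remaining claims.
\end{proof}

\subsection{A family of controlled solutions}

Let $\psi^\sharp$ be a mollification of $\psi(0)$ with $\|\psi^\sharp-\psi(0)\|\le\delta$ and $\|\psi^\sharp\|_{H^{21}}\le\Lambda^C$. Let $\kappa(x)\ge0$ be smooth, equal to $0$ on $I_2$ and to $\Lambda^{C_1}$ at distance at least $1$ from $I_2$, with $C_1$ large. For $0\le\theta\le\sigma^3$, let $s^\theta$ be the solution with $s^\theta(0)=s(0)$, with the same noise, and with the control
\[
f^\theta=\theta\,\psi^\sharp\,1_{\{t\le1\}}-\kappa\,(s^\theta-s).
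\]
This control is adapted, and $s^0=s$. Its first term excites the instability. Its second term prevents the exterior from amplifying the perturbation.

Let $t_*\le\tau$ be the largest time up to which, for all $\theta$, the control is small, property (A) holds, and
\begin{equation}\label{eq:boot}
\mathcal D^\theta(t):=\int_0^tD_{5\II}(s^\theta)\,dt\le\eps^2R^{-4}\tau .
\end{equation}
We shall improve all three conditions strictly on $[0,t_*]$, so that $t_*=\tau$ by continuity. Since the control is small, $s^\theta-s$ is negligible near $X_\pm$. Hence Lemma~\ref{lem:wall} holds for every $s^\theta$. In the next two lemmas, $h$, $J$ and $D$ refer to $s^\theta$, and all times are in $[0,t_*]$.

\begin{lem}\label{lem:flux}
The inequalities in {\rm(A)} hold strictly. On $I_2$, enlarged by one droplet on each side,
\begin{equation}\label{eq:sharp}
\sup_tD+\int n_J^2\,dt\le G^C\eps^2R^{-4}.
\end{equation}
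\end{lem}

\begin{proof}
Apply~\eqref{eq:lag} to $J$, with the square of a transported cutoff that vanishes near $X_\pm$ and equals $1$ on the part of the train outside $\Omega$. The terms supported in $\Omega$ are controlled by~\eqref{eq:wall}. By Lemma~\ref{lem:basic} and $D\le\delta^2gR^{-4}$, the cubic terms in~\eqref{eq:hess} satisfy
\[
\int|J_x|\mu_x^2\ls\sqrt Rn_JY_J^2+n_JY_J\sqrt D=\delta'\,(n_J^2+R^{-3}D).
\]
The first estimate of Lemma~\ref{lem:basic} and~\eqref{eq:boot} therefore give, on the whole train,
\begin{equation}\label{eq:crude}
\sup_tD+\int n_J^2\,dt\ls\eps^2R^{-7}\tau\la\eps^2gR^{-4}.
\end{equation}
This improves the bound on $D$. It also gives $\int\|h_t\|_\infty\,dt\la\eps g$, which improves the bounds on the contact points, on the gaps, and on $h(t)-h(0)$. The lengths of the end droplets are controlled by Lemma~\ref{lem:wall}.

In the short gap case, \eqref{eq:frozen} now holds with $\eps$ in place of $\delta$, which improves the bounds on $\mu$ and $T$. In the long gap case, the bound on $T$ is improved by Lemma~\ref{lem:profile}(c). For $\mu$, let $\chi_i(x)$ be a cutoff equal to $1$ within distance $g/8$ of $\Delta_i(0)$, and to $0$ beyond distance $g/4$. The mass $\int\chi_iu$ of a complete droplet changes by $\ls\int\sqrt{D/g}\,dt\la\eps R^2$. Lemma~\ref{lem:profile}, applied with the actual pressure and with $\sqrt\eps$ in place of $\delta$, then gives $|\mu-p|\le G^C\sqrt\eps\,p$ at its contact points. For the end droplets this follows from Lemma~\ref{lem:wall}, by averaging $\mu$ over part of the core.

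In the short gap case, \eqref{eq:crude} implies~\eqref{eq:sharp}. In the long gap case, cut $J$ off in the two outermost gaps. Multiply by a slow weight $\omega\le1$ that equals $1$ on the enlarged $I_2$ and is $\ls e^{-G}$ in those gaps. Call the result $\tilde S$. The cutoff produces only negligible terms.

By Lemma~\ref{lem:spec}, \eqref{eq:moment} and Lemma~\ref{lem:profile}(c), we have $Q(\tilde S)\ge\frac12G^{-2}n(\tilde S)^2-G^C\lambda_0D$. The two integrals in~\eqref{eq:weight} coincide, and by~\eqref{eq:tri} they are
\[
\la\sqrt{\lambda_0}\,\|\tilde S\|_*\,Y(\tilde S)\,(\sqrt RY_J+\sqrt D).
\]
Put $\beta_0=\eps+R^2\sqrt D+R^{7/2}n_J$. By~\eqref{eq:Y} and~\eqref{eq:crude},
\[
\big(RY_J^2+D+\sqrt Rn_J\big)Y(\tilde S)^2\la\lambda_0\beta_0\|\tilde S\|\,\|\tilde S\|_* .
\]
Young's inequality in~\eqref{eq:weight} now yields
\[
\frac d{dt}\|\tilde S\|^2+\tfrac12G^{-2}n(\tilde S)^2\le G^C\lambda_0D+G^C\lambda_0\beta_0^2\|\tilde S\|^2 .
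\]
By~\eqref{eq:boot} and~\eqref{eq:crude}, $\int\lambda_0\beta_0^2\,dt\la\eps^2$. Gronwall's inequality proves~\eqref{eq:sharp}.
\end{proof}

\subsection{Exponential separation}

The derivative $S=\partial_\theta s^\theta$ solves
\[
S_t=\mathcal AS-\kappa S+\psi^\sharp1_{\{t\le1\}},\qquad S(0)=0 .
\]
We measure it with a linear functional $\Phi$ that does not depend on $\theta$ or $t$. In the short gap case, $\Phi(S)=\int\psi(0)S/h(0)$. In the long gap case, $\Phi(S)$ is the integral of $\psi(0)S$ over the middle thirds of the initial gaps. In both cases $|\Phi(S)|\le2\|S\|$ and $\Phi(\psi(t))\ge1/4$.

\begin{lem}\label{lem:growth}
We have $\|S\|\ls e^{\lambda t}$ and $\|\kappa S\|\le\Lambda^Ce^{-G}e^{\lambda t}$. For $t\ge1$, $\Phi(S)\ge\frac15e^{\lambda t}$.
\end{lem}

\begin{proof}
\emph{Localization.} Let $\varphi$ be smooth, equal to $0$ within distance $1$ of $I_2$ and to $1$ beyond distance $2$. Test the equation with $e^{2\Lambda\varphi}S/h$. By Lemma~\ref{lem:rough},
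\[
\frac d{dt}\|e^{\Lambda\varphi}S\|^2+\|(e^{\Lambda\varphi}S)_{xx}\|_{L^2}^2\le\int(\Lambda^C-\kappa)e^{2\Lambda\varphi}S^2/h .
\]
For large $C_1$, the integrand is nonpositive where $\varphi\ne0$. So on $\{\varphi=1\}$, the norm of $S$ in $L^\infty_tL^2\cap L^2_tH^2$ is at most $e^{-\Lambda/2}$ times its previous supremum in $L^2$ on $\{\varphi=0\}$. We may therefore cut $S$ off between the distances $2$ and $3$ from $I_2$. The errors are negligible even after multiplication by $e^{2G}$.

\emph{Translations.} On the region of~\eqref{eq:sharp}, put $\beta=\eps+R^2\|J\|_*$. Then
\begin{equation}\label{eq:beta}
R^2\sqrt D\le G^C\eps,\qquad\int\lambda_0\beta^2\,dt\le G^C\eps^2,\qquad
n_J\le\frac{\beta\sqrt{\lambda_0}}{R^2},\qquad Y_J\la\frac\beta{R^2\sqrt g}.
\end{equation}
In the short gap case, put $Z=S$ and $b_i=0$. In the long gap case, for the droplets of $I_2$, put
\[
u_i=\chi_iu,\qquad b_i=\frac{\langle S,u_i\rangle}{\|u_i\|^2},\qquad Z=S-\sum_ib_iu_i,\qquad F_i=\partial_tu_i-\mathcal Au_i ,
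\]
with $\chi_i$ as in the previous proof. Then $\|u_i\|\simeq R$ and $\kappa u_i=0$. The orthogonality $\langle Z,u_i\rangle=0$ gives $|\int_{\Delta_i}Z|\la\|Z\|_i$. The equation for $Z$ has the additional source $-\sum_i(\dot b_iu_i+b_iF_i)$. We claim that, apart from the contribution of $\psi^\sharp$ to $\dot b_i$,
\begin{equation}\label{eq:trans}
R|\dot b_i|\la\lambda_0\beta\big(\|Z\|_{*,i}+R|b_i|\big),\qquad
|\langle F_i,S'\rangle|\la R\lambda_0\beta\|S'\|_{*,i}\quad\text{for any }S' .
\end{equation}

Put $\varrho=R^{-1}g^{-1/2}$. On the support of $\chi_i'$ we have $|u|\ls1/R$ and $\|h_x\|_{H^2}\ls\sqrt D\ls\varrho$. By the two forms of~\eqref{eq:lin},
\[
\frac d{dt}\langle S,u_i\rangle=-\int\chi_i'(u\HH w+h_xw_x-h_{xx}w)-\int\chi_i\frac{\mu_xw-\xi J_x}h .
\]
The first integral is $\ls\varrho\,(n_i(Z)+\varrho|b_i|)$. The second is
\[
\la\sqrt{RD}\,n_i(Z)+(Y_J+\varrho\sqrt D)|b_i|+\sqrt Rn_J\|S\|_i .
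\]
Also, $\frac d{dt}\|u_i\|^2=-\int(\chi_i^2(1-h^{-2}))_xJ$ has modulus $\ls Y_J+\varrho\sqrt D$. With~\eqref{eq:beta} and $g\ls R^2$, this gives the first bound in~\eqref{eq:trans}.

Since $u$ solves~\eqref{eq:lin}, $F_i$ is supported where $\chi_i'\ne0$, and $\|F_i\|_{L^2}\ls\varrho/g$. On each side of the droplet, its integral is $-\int\chi_i'J=O(\sqrt{D/g})$. Poincar\'e's inequality gives $|\langle F_i,S'\rangle|\ls\sqrt{D/g}\,Y_i(S')+\varrho\,n_i(S')$. This is the second bound.

\emph{The upper bound.} Below, $o(1)$ denotes quantities that tend to zero as $\LL\to\infty$. Let $\omega\ge1$ be a slow weight that equals $1$ on $I_1$ and $e^G$ at the ends of $I_2$. Put
\[
\mathcal Z^2=\|\omega Z\|^2+R^2\sum_i\omega_i^2b_i^2 .
\]
By~\eqref{eq:tri} and~\eqref{eq:beta}, any two functions $S_1,S_2$ satisfy, locally and globally,
\begin{equation}\label{eq:cubic}
\int\big(|\mu_xw_1\xi_2|+|J_x\xi_1\xi_2|\big)\la\lambda_0\big(G^C\eps\|S_1\|_*+\beta\|S_1\|\big)\|S_2\|_* .
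\end{equation}
We insert~\eqref{eq:trans} and~\eqref{eq:cubic} into~\eqref{eq:weight} for $Z$. The damping term has the favorable sign. By~\eqref{eq:moment}, the penalty in $\PP(\omega Z)$ is $\la\lambda_0(G^{-1/2}\|\omega Z\|^2+G^{-6}\|\omega Z\|_*^2)$. All multiples of $n(\omega Z)^2$ are absorbed by Lemma~\ref{lem:spec}. In the long gap case, the source contributes to $(Rb_i)_i$ a vector of length $\ls G^{-1/2}$. We obtain
\[
\frac12\frac d{dt}\mathcal Z^2+\frac12\PP(\omega Z)\le\big(\lambda+G^{-1/4}\lambda+G^C\lambda_0\beta^2\big)\mathcal Z^2+(1+o(1))\mathcal Z\,1_{\{t\le1\}} .
\]
Since $\lambda\tau\simeq\LL$, it follows that
\begin{equation}\label{eq:upper}
\mathcal Z\le(1+o(1))e^{\lambda t},\qquad\int e^{-2\lambda t}\PP(\omega Z)\,dt\ls1,\qquad
\int e^{-2\lambda t}\lambda_0\|\omega Z\|_*^2\,dt\le G^C .
\end{equation}
This proves the first two claims.

\emph{The lower bound.} Since $\omega=1$ and $\kappa=0$ on the support of $\psi$,
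\[
\frac d{dt}\langle\psi,Z\rangle=\lambda\langle\psi,Z\rangle-\PP(\psi,\omega Z)+(1+o(1))1_{\{t\le1\}}+\mathcal R .
\]
The remainder contains $\langle\psi_t,Z\rangle$, the terms~\eqref{eq:trans} and~\eqref{eq:cubic}, and the two small terms in $\PP$. Thus
\[
|\mathcal R|\le G^{-1/4}\lambda\mathcal Z+G^C\lambda_0\beta\big(\mathcal Z+\|\omega Z\|_*\big).
\]
By~\eqref{eq:beta} and~\eqref{eq:upper}, $\int e^{-\lambda t}|\mathcal R|\,dt=o(1)$. Cauchy's inequality for the nonnegative form $\PP$ gives
\[
\int e^{-\lambda t}|\PP(\psi,\omega Z)|\,dt\ls(G^{-1/3}\lambda\tau)^{1/2}=o(1).
\]
Hence $e^{-\lambda t}\langle\psi,Z\rangle=1+o(1)$ for $t\ge1$. Together with~\eqref{eq:upper}, this shows $\|e^{-\lambda t}Z-\psi\|=o(1)$. The last claim follows because $\Phi(S)=\Phi(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inst}]
Integrating Lemma~\ref{lem:growth} in $\theta$, we get $\|\kappa(s^\theta-s)\|\le\Lambda^Ce^{-G}$. By interpolation with Lemma~\ref{lem:rough}, the norms of $f^\theta$ in the definition of a small control are at most $\sigma^{5/2}$.

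Next, $\partial_\theta E(s^\theta)=-\int\mu_xS$ has modulus at most $G^C\eps R^{-2}e^{\lambda t}$, by~\eqref{eq:sharp}. Subtract the energy identities for $s^\theta$ and $s$. These solutions differ negligibly outside $5\II$, so
\[
\mathcal D^\theta(t)\le D_*\tau+G^C\eps R^{-2}\rho\le\tfrac12\eps^2R^{-4}\tau .
\]
Together with Lemma~\ref{lem:flux}, this improves all the conditions that define $t_*$. Hence $t_*=\tau$.

By Lemma~\ref{lem:growth}, $\Phi(s^\theta(\tau)-s(\tau))\ge\rho/5$ for $\theta=\sigma^3$. On the other hand, $\Phi(s^\theta)$ changes by at most $2\sqrt{\tau\mathcal D^\theta(\tau)}$ during $[0,\tau]$. For $\theta=0$ this is much less than $\rho$. So for $\theta=\sigma^3$,
\begin{equation}\label{eq:loud}
\mathcal D^\theta(\tau)\gtrsim\rho^2/\tau\gtrsim\eps^3\LL^{-2}R^{-4}\tau\gg D_*\tau\qquad\text{on }\mathcal Q .
\end{equation}

Switch the control $f=f^{\sigma^3}$ off if $\int\|f\|_{H^{20}}^2\,dt$ reaches $\sigma^4$, or if either solution ceases to exist. This does not happen on $\mathcal Q$. By Girsanov's theorem~\cite{DZ}, the law of $\mathcal W+\sigma^{-1}\int f\,dt$ has relative entropy at most $\sigma^2/2$ with respect to that of $\mathcal W$. By Pinsker's inequality, the two laws differ by at most $\sigma$ in total variation. By pathwise uniqueness, the controlled solution is the solution of~\eqref{eq:spde} driven by the shifted noise. Therefore~\eqref{eq:loud} gives, conditionally on the past,
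\[
\mathbb P(\mathcal Q)\le\mathbb P\big(\mathcal D^{\sigma^3}(\tau)>2D_*\tau\big)\le\mathbb P\big(\mathcal D^0(\tau)>D_*\tau\big)+\sigma\le1-\mathbb P(\mathcal Q)+\sigma .
\]
This completes the proof.
\end{proof}

\section{The coarsening rate analysis}\label{sec:rate}

Let $a$ be a large constant, and put
\[
r_n=a^nr_0,\qquad L_n=Kr_n^2,\qquad t_0=0,\qquad t_{n+1}=t_n+L_n^2r_n .
\]
We consider the statement
\[
(H_n)\qquad\|s(t_n)\|_\infty\le L_n,\qquad\int_Ie(t_n)\le L_n/r_n\quad\text{whenever }|I|=L_n .
\]
By~\eqref{eq:data}, $(H_0)$ holds. Fix $n$ with $L_{n+1}\le\Lambda$, and write $r=r_n$, $L=L_n$ and $\ell=a^2L$.

\begin{lem}\label{lem:stage}
Assume $(H_n)$ and $\mathcal G_t$, with $t\le t_{n+1}$. On $[t_n,t]$, every exponential weight at scale $\ell$ satisfies
\begin{equation}\label{eq:step}
\|s\|_\infty\le CaL,\qquad E_\chi+\int_{t_n}D_\chi\,dt\le\frac{C\ell}r,\qquad
\frac d{dt}E_\chi+\frac12D_\chi\le\frac{Ca}{\ell r^2},
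\end{equation}
with $C$ independent of $a$.
\end{lem}

\begin{proof}
Suppose provisionally that $\|s\|_\infty\le\ell$, and that the second bound holds for all centers. Then
\[
\int\chi|s|\le C\ell L+C\int\sqrt{\ell D_\chi}\,dt\le C\ell L .
\]
Since $s_x\ge-\bar h$, this implies $\|s\|_\infty\le C\sqrt{\ell L}=CaL$.

Apply Lemma~\ref{lem:press} on intervals $I$ of length $CaL$. It gives
\[
\int_I\big((1+h)\mu^2+|\mu|e\big)\le C\big(E_I^2/|I|+|I|^2D_I\big),\qquad E_I/|I|\le Ca/r .
\]
Hence the last integral in~\eqref{eq:local} is at most $C(a\ell r^{-2}+a^2L^2D_\chi)$. For large $a$ this yields the third bound. The integral of its right side over $[t_n,t_{n+1}]$ is $Ca^{-3}\ell/r$, so the provisional assumptions persist.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We fix $a$, and first show that $(H_n)$ implies $(H_{n+1})$ on $\mathcal G_{\Lambda^3}$, outside an event of probability $\Lambda e^{-cK}$. Take weights $\chi$ whose centers form a grid of mesh $\simeq\ell$. Suppose that each of them satisfies $E_\chi\le a^{-2}\ell/r$ at some time in $[t_n,t_{n+1}]$. By~\eqref{eq:step}, each then satisfies $E_\chi(t_{n+1})\le2a^{-2}\ell/r$, and $(H_{n+1})$ follows.

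It remains to estimate, for one weight, the probability that $E_\chi>a^{-2}\ell/r$ throughout. In that case $\int_\II e\gtrsim L/r$ throughout, for a fixed interval $\II$ of length $CL$. By~\eqref{eq:step}, the bounds~\eqref{eq:stage} hold. Moreover, for a suitable $C_*$,
\begin{equation}\label{eq:budget}
\int_{t_n}^{t_{n+1}}D_{5\II}\,dt\le\tfrac1{10}D_*(t_{n+1}-t_n).
\end{equation}
We run a sequence of trials. Each starts at the first time after the previous one at which the hypotheses of Theorem~\ref{thm:inst} hold, and has the corresponding duration $\tau_j$ and event $\mathcal Q_j$. We stop before a trial would pass $t_{n+1}$. Note that $\tau_j\le K^{-1}(t_{n+1}-t_n)$.

On the event under consideration, $D_{5\II}>D_*$ between the trials. The same holds on average during each trial for which $\mathcal Q_j$ fails. By~\eqref{eq:budget}, the trials for which $\mathcal Q_j$ holds fill at least $4/5$ of the time interval. Hence
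\[
\sum_j\tau_j\big(1_{\mathcal Q_j}-\tfrac23\big)\ge\tfrac2{15}(t_{n+1}-t_n).
\]
By Theorem~\ref{thm:inst}, the partial sums form a supermartingale. The lengths $\tau_j$ are predictable, and $\sum\tau_j^2\le K^{-1}(t_{n+1}-t_n)^2$. The Azuma--Hoeffding inequality bounds the probability by $e^{-cK}$.

There are $O(\log\Lambda)$ values of $n$. So with probability at least $1-1/\Lambda$, the event $\mathcal G_{\Lambda^3}$ holds, and so does $(H_n)$ up to the first index $\bar n$ with $L_{\bar n+1}>\Lambda$.

Let $r_0^5\le t\le\Lambda^{5/2}$, and let $n\le\bar n$ be maximal with $t_n\le t$. Then $r_n\ls t^{1/5}\ls K^{1/2}r_n$. The bounds~\eqref{eq:stage} hold at time $t$ with $r=r_n$. For $n<\bar n$ this is Lemma~\ref{lem:stage}. For $n=\bar n$ it follows from the decay of the total energy and the conservation of mass, after subtracting a constant from $s$. On any interval of length $CL_n$, Lemma~\ref{lem:press} now gives
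\[
r_n\ls\max_Ih\ls K^{2/3}r_n,\qquad\frac1{K^{2/3}r_n}\ls\frac1{|I|}\int_Ie\ls\frac1{r_n}.
\]
Since $K$ is a fixed power of $\LL$, this proves~\eqref{eq:law}.

Each such interval contains a dry point and a point of height $\gtrsim r_n$, which gives the lower bound for $N(t)$. Each component counted by $N(t)$ has energy at least a constant times its height, because $e\ge|h_x|\sqrt{2U}$. This gives the upper bound, and the proof is complete.
\end{proof}

\section{Concluding remarks}\label{sec:end}

The Glasner--Witelski coarsening law has been established, from both sides and up to logarithms, for the one-dimensional thin film equation with a Lennard-Jones potential, linear mobility and vanishingly small noise. The noise enters only through the change of measure at the end of Section~\ref{sec:inst}. Its amplitude costs a power of $\log(1/\sigma)$, which we have not tried to optimize.

Several cases are not covered. The theorem starts after dewetting, so it says nothing about the first instability of a flat film. It does not apply when the randomness is only in the initial data. The linear mobility is used in an essential way in~\eqref{eq:crude}, which keeps a short gap nearly frozen while the instability grows. The constant mobility of~\cite{ZWWZ}, the no-slip mobility $h^3$ and two-dimensional substrates would need further arguments.

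\end{document}
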